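\documentclass{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{cormain}[main]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\bA}{\mathbb A}
\newcommand{\bH}{\mathbb H}
\newcommand{\bL}{\mathbb L}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\fuk}{\mathcal F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\vp}{\mathsf p}
\newcommand{\Nef}{\mathsf N}
\newcommand{\Xb}{\overline X}
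\newcommand{\Mb}{\overline M}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\OC}{\mathcal{OC}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\KS}{KS}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Tw}{Tw}

\title[Mirror symmetry for non-ambient K\"ahler forms]{Homological mirror symmetry for Greene--Plesser mirrors with non-ambient K\"ahler forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth Greene--Plesser Calabi--Yau hypersurface of dimension at least three, with toric boundary $D$. Sheridan and Smith proved homological mirror symmetry for K\"ahler classes restricted from the ambient toric variety. We prove it for every K\"ahler class which is a positive combination of the components of $D$. This is the whole cone on which the relative Fukaya category of $(X,D)$ is defined. The mirror is a deformation of the Greene--Plesser mirror which in general leaves the family of hypersurfaces. It is a noncommutative crepant resolution of a projective Calabi--Yau variety, and in dimension three it can be taken to be a smooth projective Calabi--Yau threefold. The main step is to show that the mirror map is \'etale over the entire cone.
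\end{abstract}

\maketitle

\section{Introduction}

\subsection{Non-ambient K\"ahler classes}

Greene and Plesser \cite{GP} found mirror pairs among Calabi--Yau hypersurfaces in quotients of weighted projective spaces, and Batyrev \cite{Bat} explained them by duality of reflexive polytopes. Toric divisors on one side correspond to monomials in the equation on the other. This correspondence misses some moduli. A toric divisor may meet the hypersurface in several components, and then there are K\"ahler classes which are not restricted from the ambient variety. They are expected to correspond to `non-polynomial' deformations of the mirror, such as those constructed by Mavlyutov \cite{Mav}.

Homological mirror symmetry was proved for the quartic surface by Seidel \cite{Sei}, for Calabi--Yau hypersurfaces in projective space by Sheridan \cite{She15}, and for generalized Greene--Plesser mirrors with ambient K\"ahler forms by Sheridan and Smith \cite{SS}. Ganatra, Hanlon, Hicks, Pomerleano and Sheridan gave an arithmetic refinement for Greene--Plesser mirrors \cite{GHHPS1}, and treated a class of Batyrev mirror pairs \cite{GHHPS2}. The foundations assumed in these works have been supplied for the relative Fukaya category in \cite{PS,She25,GS}. Hacking and Keating \cite{HK} proved the conjecture for all $K3$ surfaces with integral K\"ahler class.

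In higher dimensions the non-ambient classes have remained out of reach. The problem is posed in \cite[\S1.6]{SS}. The versality theorem of \cite{She20} is not known to apply to such classes, and \cite{GHHPS2} excludes them by a `connectedness condition'. There are two difficulties. One must produce the mirror, and one must prove that it is smooth. The smoothness proofs in \cite{SS,GHHPS1} use an explicit equation together with the convexity of the piecewise-linear function defined by the K\"ahler class. Neither is available here.

We resolve both difficulties for Greene--Plesser mirrors. The two sides are described in \S\S\ref{s:data}--\ref{s:B}, and the results are stated in \S\ref{s:main}.

\subsection{Toric data}\label{s:data}

We use the data of \cite[\S1.2]{SS} with $r=1$. Let $n\ge3$ and $I=\{1,\dots,n+2\}$, and let $d_i$ be positive integers with $\sum_{i\in I}1/d_i=1$. For $m\in\Z^I$ put $\deg m=\sum m_i/d_i$. For $K\subset I$ put $e_K=\sum_{i\in K}e_i$. Let $\Mb\subset\Z^I$ be a sublattice which contains $e_I$ and all $d_ie_i$, and on which $\deg$ is integral. Set
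\[
M=\Mb/\Z e_I,\qquad G=\Z^I/\Mb,\qquad G^*=\Hom(G,\C^*)\subset SL(\C^I).
\]
Let $\Xi_0$ be the set of $\vp\in\Mb\cap\Z_{\ge0}^I$ of degree $1$ with at least two zero entries. We identify it with its image in $M$.

Let $\Sigma'$ be the complete fan in $M_\R$ with rays through the $e_i$. We fix $\lambda^0\in\R_{>0}^{\Xi_0}$ satisfying the MPCS condition of \cite{SS}. Thus $\vp\mapsto\lambda^0_\vp$ extends to a strictly convex piecewise-linear function on a simplicial refinement $\Sigma$ of $\Sigma'$ with rays $\Xi_0$, and every cone of $\Sigma$ which misses the interiors of the maximal cones of $\Sigma'$ is smooth. Such a vector always exists when $n=3$.

\subsubsection{Running example}
Take $(d_i)=(3n,\dots,3n,3,3)$, and let $\Mb$ be generated by $e_I$ and the $d_ie_i$. Then $\Xi_0$ consists of the $d_ie_i$ and the point $(3,\dots,3,0,0)$.

\subsection{Symplectic construction}\label{s:A}

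Let $Y$ be the toric variety of $\Sigma$. The inclusion $M\subset\Z^I/\Z e_I$ gives a map $Y\to\mathbb P^{n+1}$ which is generically a $G$-cover. Let $X\subset Y$ be the proper transform of $\{\sum x_i=0\}$. It is a smooth Calabi--Yau $n$-fold. The toric boundary cuts out a simple normal crossings divisor $D\subset X$, with irreducible components $D_p$ for $p\in P$. Let $\iota:P\to\Xi_0$ record which toric divisor contains $D_p$, and set
\[
\Amp(X,D)=\Big\{\lambda\in\R_{>0}^P:\ \sum_p\lambda_pD_p\text{ is ample}\Big\}.
\]
We regard $\lambda^0$ as an element of $\Amp(X,D)$ by composing with $\iota$.

Let $\Lambda$ be the universal Novikov field over $\C$, with variable $q$. For $\lambda\in\Amp(X,D)$, let $\omega_\lambda$ be a K\"ahler form in the class $\sum\lambda_pD_p$. We write $\fuk(X,\omega_\lambda)$ for the $\Z$-graded $\Lambda$-linear category $\fuk(X,D,\lambda;\Lambda)^{\mathsf{bc}}$ of \cite[\S1.4]{PS}. Its objects are exact branes in $X\setminus D$ equipped with bounding cochains.

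\subsubsection{Running example}\label{s:ex}
Here $X$ resolves the hypersurface
\[
\{y_1^{3n}+\dots+y_n^{3n}+y_{n+1}^3+y_{n+2}^3=0\}\subset\mathbb P(1,\dots,1,n,n).
\]
The single exceptional toric divisor meets $X$ in three disjoint copies $E_1,E_2,E_3$ of $\mathbb P^{n-1}$, with normal bundle $\cO(-n)$. They are sections of a fibration $X\to\mathbb P^{n-1}$ by plane cubics. Together with the pullback $F$ of the hyperplane class they form a basis of $H^2(X;\R)$. A class $aF+\sum c_sE_s$ is ambient only if $c_1=c_2=c_3$.

Over a zero of $\sum_{i\le n}y_i^{3n}$ the fibre consists of three lines, each meeting exactly one $E_s$. Pairing with these lines, and with lines in the $E_s$, shows that a K\"ahler class has $a>nc_s>0$ for all $s$. Now $F$ and the $E_s$ are classes of components of $D$, so a class in the interior of the cone they span is a positive combination of all the $D_p$. Thus \emph{every} K\"ahler class on $X$ comes from $\Amp(X,D)$.

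\subsection{Algebraic construction}\label{s:B}

Let $k\supset\C$ be a field. Grade $S=k[z_i]_{i\in I}$ by $\hat G=\Z^I/(\Mb\cap\ker\deg)$, and let
\[
\check Y=[(\bA^I\setminus0)/\Hom(\hat G,\Gm)].
\]
Each $\chi\in\hat G$ gives a line bundle $\cO(\chi)$. We write $\cO(1)$ for the anticanonical bundle $\cO(e_I)$. A non-zero $G^*$-invariant polynomial $W$ of degree $1$ defines a hypersurface $H_W\subset\check Y$. The Greene--Plesser mirror family is given by
\begin{equation}\label{e:W}
W_a=-z^{e_I}+\sum_{\vp\in\Xi_0}a_\vp z^\vp .
\end{equation}

Let $\chi_1,\dots,\chi_h$ be the elements of $\hat G$ with degree in $[0,1)$, listed by non-increasing degree. They represent the cosets of $\Z e_I$, so $h=|G|$. Put $\cU=\bigoplus_j\cO(-\chi_j)$ and
\[
A(W)=\bigoplus_{l\ge0}\Hom_{H_W}(\cU,\cU(l)).
\]
As an algebra $A(W)\cong(S/W)\rtimes G^*$. Let $A^0=A(W_0)$, taken over $\C$. Its centre is $(S/W_0)^{G^*}$.

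\begin{defn}
A \emph{central deformation} of $A^0$ over a complete local Noetherian $\C$-algebra is a degreewise free graded algebra $A$ which reduces to $A^0$, and whose centre $Z(A)$ surjects onto $Z(A^0)$.
\end{defn}

Equivalently, in each degree the matrix of commutators with a set of generators has constant rank. This is a closed condition. It implies that $Z(A)$ is degreewise free and commutes with base change. A central deformation defines a projective scheme $\Xb=\operatorname{Proj}Z(A)$ with a coherent sheaf of algebras $\cA=\tilde A$. We write $\check X=(\Xb,\cA)$, and $Coh(\check X)$ for the category of coherent right $\cA$-modules. For $A=A(W)$ this category is $Coh(H_W)$.

Let $V=\Spec\cO_V$ be the base of the miniversal central deformation of $A^0$. Our mirrors are the fibres $\check X_b$ over $\Lambda$-points $b$ of $V$. Besides \eqref{e:W}, this family has directions which come from the codimension-two orbifold strata of $\check Y$. They are global versions of the deformations of Kleinian singularities in \cite{CBH}. In the running example there are two of them.

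\subsection{Main results}\label{s:main}

\begin{main}\label{t:A}
There is an isomorphism $\cO_V\cong\C[[b_p]]_{p\in P}$. For every $\lambda\in\Amp(X,D)$ there is a point $b=b(\lambda)\in\Lambda^P$, with coordinates of positive valuation, and a quasi-equivalence of $\Z$-graded $\Lambda$-linear $A_\infty$ categories
\[
D^\pi\fuk(X,\omega_\lambda)\simeq D^bCoh(\check X_b).
\]
Here $\Xb_b$ is a normal projective variety with trivial canonical bundle and rational singularities, and $\cA_b$ is a noncommutative crepant resolution of it. For $\lambda$ near $\lambda^0$ we have $\operatorname{val}(b_p)=\lambda_p$.
\end{main}

\begin{cormain}\label{t:B}
If $n=3$, then for every $\lambda\in\Amp(X,D)$ the category $D^\pi\fuk(X,\omega_\lambda)$ is the derived category of a smooth projective Calabi--Yau threefold over $\Lambda$, namely a crepant resolution of $\Xb_{b(\lambda)}$.
\end{cormain}

The larger mirror family cannot be avoided.

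\begin{cormain}\label{t:C}
Suppose that $\iota$ is not injective, and that the entries of $\lambda\in\Amp(X,D)$ are linearly independent over $\Q$. Then $D^\pi\fuk(X,\omega_\lambda)$ is not quasi-equivalent to $D^bCoh(H_{W_a})$ for any $a\in\Lambda^{\Xi_0}$.
\end{cormain}

The point $b(\lambda)$ is the value at $r_p=q^{\lambda_p}$ of a mirror map $\Psi:\Spec R\to V$, where $R$ is the coefficient ring of the relative Fukaya category (\S\ref{s:ring}). Theorem \ref{t:A} needs no genericity or convexity hypothesis on $\lambda$ because of the following result.

\begin{main}\label{t:D}
The Jacobian $J=\det\big(r_p\,\partial\Psi^*b_{p'}/\partial r_p\big)$ is non-zero at every point of $\Spec R$ where the monomials are invertible.
\end{main}

\begin{rmk}
In the running example, Theorem \ref{t:A} covers the entire four-dimensional K\"ahler cone, while \cite{SS,GHHPS1} cover a two-dimensional slice. When $\iota$ is bijective, the family over $V$ is \eqref{e:W}, by Lemma \ref{l:tangent}. Theorem \ref{t:A} then gives a hypersurface mirror for all $\lambda\in\Amp(X,D)$, whether or not $\lambda$ is ample on $Y$.
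\end{rmk}

\begin{rmk}
One would like Theorem \ref{t:A} for every K\"ahler class. By Lemma \ref{l:div}, the image of $\Amp(X,D)$ is an open convex subcone of the K\"ahler cone. We do not know whether it is always the whole cone, and we prove nothing outside it. We also do not treat $K3$ surfaces, or the complete intersections ($r>1$) of \cite{SS}.
\end{rmk}

\subsection{Outline}

We follow Seidel's strategy \cite{Sei} of deforming the Fukaya category of $X\setminus D$. Section \ref{s:fuk} collects the Floer-theoretic input, which includes the theorem of \cite{SS} at the single point $\lambda^0$. In \S\ref{s:coord} we use spherical twists to build a graded algebra from the Lagrangian spheres of \cite{SS}. We show that it is a central deformation of $A^0$, and that it determines the category which the spheres generate. This defines $\Psi$. In \S\ref{s:vers} we show that $V$ is smooth, and that the mirror is smooth wherever $J\neq0$.

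Section \ref{s:etale} proves Theorem \ref{t:D}. Along a component of $\{J=0\}$, the map $\Psi$ either contracts a divisor or ramifies. Positivity of the Hodge bundle excludes contraction. Ramification would give a linear symmetry of $H^2(X)$, like the Weyl reflections found in \cite{KMP} on the boundary of the K\"ahler cone. We show that such a symmetry would move $\lambda^0$ by a non-zero effective divisor of volume zero, which is absurd.

\section{The relative Fukaya category}\label{s:fuk}

\subsection{The divisor}

Put $m_\vp=|\iota^{-1}(\vp)|$. Let $G^*_{ij}\subset G^*$ be the subgroup which fixes all coordinates except $z_i$ and $z_j$. The \emph{weight} of $u\in\Z^P$ is $\sum u_p\,\iota(p)\in M$. Let $H_2\subset\Z^P$ be the lattice of vectors of weight zero.

\begin{lem}\label{l:div}
\begin{enumerate}[(1)]
\item The group $G$ acts transitively on $\iota^{-1}(\vp)$. If $\vp$ has exactly two zero entries, in positions $i$ and $j$, then $m_\vp=|G^*_{ij}|$. Otherwise $m_\vp=1$.
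\item The classes $D_p$ give an isomorphism
\[
H^2(X;\C)\cong\C^P/\Hom(M,\C)=\Hom(H_2,\C),
\]
and $H^1(X;\C)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
In the torus orbit of $\vp$, the equation of $X$ is $\sum_{\vp_i=0}x_i=0$. If there are at least three terms, this is a non-degenerate hypersurface whose Newton polytope has dimension at least two, so it is irreducible. With two terms the equation is $x_i/x_j=-1$. The number of components is then the divisibility of $m\mapsto m_i-m_j$ on $\Mb$. This is the number of $\zeta$ such that $(g_i,g_j)=(\zeta,\zeta^{-1})$ defines an element of $G^*$. The functional is primitive on $\Z^I$, so $G$ permutes the components transitively.

For $l\le2<n$, the Lefschetz theorem for hypersurfaces in tori \cite{DK} gives $H^l(X\setminus D)=\wedge^l\Hom(M,\C)$, pure of Hodge weight $2l$. Hence $H^l(X)\to H^l(X\setminus D)$ vanishes for $l=1,2$. Part (2) follows from the exact sequence of the pair $(X,X\setminus D)$.
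\end{proof}

\subsection{Coefficient ring}\label{s:ring}

For each $\vp\in\Xi_0$, strict convexity gives a linear function $\ell_\vp$ on $M_\R$ such that $\lambda^\vp=\lambda^0-\ell_\vp\circ\iota\in\R^P$ is non-negative and vanishes exactly on $\iota^{-1}(\vp)$. The divisor $\lambda^\vp$ has the same class as $\lambda^0$, so it is ample.

Fix $\lambda\in\Amp(X,D)$. Choose a $G$-invariant rational polyhedral cone $\Nef\subset\R^P_{\ge0}$, generated by ample divisors, which contains:
\begin{itemize}
\item $\lambda$ and $\lambda^0$ in its interior;
\item a neighbourhood in $\R_{\ge0}^P$ of each $\lambda^\vp$;
\item the cone used for $\lambda^0$ in \cite[\S2.3]{SS}.
\end{itemize}
Let $NE=\Nef^\vee\cap\Z^P$ and $R=\C[[NE]]$. This is a complete normal local domain, with monomials $r^u$, maximal ideal $\fm$ and fraction field $\K$. The weights define an action of the torus $\mathbb T=\Hom(M,\Gm)$ on $R$. Put $\vartheta_p=r_p\,\partial/\partial r_p$. A subscript $\lambda$ will denote base change along $r^u\mapsto q^{\lambda(u)}$.

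The next lemma is our substitute for the `niceness' of \cite{She20}.

\begin{lem}\label{l:cone}
Let $u\in NE$ and $\vp\in\Xi_0$. If $\lambda^\vp(u)=0$, then $u$ is a non-negative combination of the $e_p$ with $\iota(p)=\vp$. If $u$ has weight $\vp$, then either $u$ is one of these $e_p$, or $\lambda^0(u)>\lambda^0_\vp$.
\end{lem}

\begin{proof}
If $\lambda^\vp(u)=0$, then $u$ is non-negative on the tangent cone of $\R^P_{\ge0}$ at $\lambda^\vp$. This gives the first claim. If $u$ has weight $\vp$, then $\lambda^0(u)=\lambda^0_\vp+\lambda^\vp(u)$, which gives the second.
\end{proof}

\subsection{Properties of the Fukaya category}

Perutz and Sheridan \cite{PS} construct a curved deformation $\fuk(X,D,\Nef)$ of $\fuk(X\setminus D)$ over $R$, with morphism spaces free of finite rank. It is independent of auxiliary choices and compatible with shrinking $\Nef$. It carries a $\Z\oplus M$-grading, as in \cite{She20,SS}. The category $\fuk(X,\omega_\lambda)$ is obtained by specializing at $\lambda$ and taking bounding cochains.

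We grade Hochschild homology cohomologically. We write $\KS(v)\in\HH^2$ for the Kodaira--Spencer class of a derivation $v$ of the coefficient ring. It is represented by $v(\mu^*)$. This class and the Getzler--Gauss--Manin connection are Morita invariant, and functors induce horizontal maps on cyclic homology \cite{SheF}.

\begin{thm}[Sheridan \cite{She25}, Ganatra--Sheridan \cite{GS}]\label{t:found}
Let $\bA$ be a non-zero full subcategory of $\fuk(X,D,\Nef)^{\mathsf{bc}}$.
\begin{enumerate}[(1)]
\item There is a graded $R$-algebra homomorphism $\CO:QH^\bullet(X;R)\to\HH^\bullet(\bA)$, with $\CO(D_p)=\KS(\vartheta_p)$.
\item There is a map $\OC:\HH_\bullet(\bA)\to QH^{\bullet+n}(X;R)$ which takes the Mukai pairing to the intersection pairing, up to sign. The trace $\int_X\OC$ is a weak proper Calabi--Yau structure over $R$.
\item If $\bA_\lambda$ is homologically smooth, then it split-generates $\fuk(X,\omega_\lambda)$, and $\CO$ and $\OC$ are isomorphisms for $\bA_\lambda$.
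\item If $\bA_\K$ is homologically smooth, then the cyclic open--closed map identifies the part of its periodic cyclic homology of the parity of $n$ with
\[
\bH=H^{ev}(X;\C)\otimes\K,\qquad\nabla_{\vartheta_p}=\vartheta_p-D_p\star .
\]
The smallest step $\HH_{-n}$ of the Hodge filtration corresponds to $\K\cdot1$.
\end{enumerate}
\end{thm}

The identity in (1) is the divisor axiom: both sides count a disc $u$ with multiplicity $u\cdot D_p$. Part (3) is the automatic generation criterion of Ganatra and Sanda. The introduction of \cite{GS} states its results over Novikov fields, and we use the versions over $R$ given by the chain-level constructions there. Note that $\K$ embeds in $\Lambda$, by specializing at any interior point of $\Nef$ with rationally independent entries.

Since $QH^{2n+2}=0$, part (1) implies
\begin{equation}\label{e:nil}
\KS(\vartheta_p)^{n+1}=0 .
\end{equation}

\subsection{The Lagrangian spheres}

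Let $\mathbb B(W)$ be the category of $\hat G$-graded matrix factorizations of $W$ whose objects are the stabilizations of $k(-\chi_1),\dots,k(-\chi_h)$.

Sheridan and Smith lift an immersed sphere in the pair of pants to embedded exact Lagrangian spheres $L_1,\dots,L_h$ in $X\setminus D$, which are permuted by $G$. Since $H^1(L_j)=H^2(L_j)=0$, each has a bounding cochain of weight zero over $R$. For the same reason, bounding cochains on $L_j$ are unique up to gauge equivalence, before or after specialization. From now on $\bA$ is the subcategory with these objects, and $\bA_0=\bA/\fm$.

By Lemma \ref{l:cone}, $e_p$ is indecomposable in $NE$. So the coefficient of $r_p$ in the $A_\infty$ structure is a cocycle. Call its class $y_p\in\HH^2(\bA_0)$.

\begin{prop}[Sheridan--Smith]\label{p:SS}
\begin{enumerate}[(1)]
\item There is an $M$-graded quasi-equivalence $\bA_0\simeq\mathbb B(W_0)$ which takes $L_j$ to $k(-\chi_j)$. Under it, $r_p$ has the weight of the coefficient $a_{\iota(p)}$ in \eqref{e:W}.
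\item There is a quasi-equivalence $\bA_{\lambda^0}\simeq\mathbb B(W_a)$ with the same effect on objects, for some $a\in\Lambda^{\Xi_0}$ such that $W_a$ has an isolated singularity.
\item No $y_p$ is nilpotent in $\HH^\bullet(\bA_0)$.
\end{enumerate}
\end{prop}

\begin{proof}
Parts (1) and (2) are proved in \cite[\S\S4.3--4.5]{SS}. The sum $\sum_{\iota(p)=\vp}y_p$ is a first-order deformation class of the ambient relative Fukaya category. By \cite[\S\S3.2--3.4]{SS} it equals $\pm z^\vp$ in an algebra where every monomial omitting two variables is non-zero. So this sum is not nilpotent. Its terms commute, so one of them is not nilpotent. Since $G$ permutes them transitively, none of them is.
\end{proof}

\section{The coordinate ring of the mirror}\label{s:coord}

\subsection{Line bundles and spherical twists}

Write $\Tw_E(F)=\Cone(\hom(E,F)\otimes E\to F)$. The following lemma combines known facts (compare \cite{Ued,HLS}). It expresses line bundles on $H_W$ by formulae which make sense in any deformation.

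\begin{lem}\label{l:helix}
For any field $k\supset\C$ and any $W$ as in \S\ref{s:B}, there is an equivalence $\Perf\mathbb B(W)\simeq\Perf H_W$ with the following property. Write $L_j$ for the image of $k(-\chi_j)$, and define recursively
\begin{equation}\label{e:helix}
U_j=\Tw_{U_{j-1}}^{-1}\cdots\Tw_{U_1}^{-1}L_j,\qquad
\Theta=\big(\Tw_{U_1}\cdots\Tw_{U_h}\big)^{-1}[2].
\end{equation}
Then $U_j\cong\cO(-\chi_j)$ and $\Theta\cong-\otimes\cO(1)$. For $W=W_0$ all of this is $\mathbb T$-equivariant.
\end{lem}

\begin{proof}
Let $B=S/W$, and let $i:H_W\to\check Y$ be the inclusion. The ring $B$ is Gorenstein with trivial Gorenstein parameter. Consider the bounded complexes of finitely generated graded $B$-modules which lie in degrees $\ge1$, and which admit no maps to any shift of $B(-\chi)$ with $\deg\chi\ge1$. By Orlov's theorem \cite{Orl}, this category maps by equivalences both to the singularity category and, by sheafification, to $D^bCoh(H_W)$.

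Let $K_j$ be the subcomplex of the Koszul resolution of $k(-\chi_j)$ over $S$ spanned by the generators of degree $<1$. The cone of $K_j\otimes_SB\to k(-\chi_j)$ lies in degrees $\ge1$, because $B$ agrees with $S$ in degrees $<1$. Neither term has maps to shifts of $B(-\chi)$ with $\deg\chi\ge1$. So, up to an overall shift, $L_j=i^*E_j$, where $E_j$ is the sheafification of $K_j$.

The bundles $\cO(-\chi_j)$ form a full strong exceptional collection on $\check Y$. The complex $\hom(\cO(-\chi_l),E_j)$ is the $\chi_l$-graded part of the Koszul resolution. It is $k$ if $l=j$, and acyclic otherwise. Hence $E_j$ is the left mutation of $\cO(-\chi_j)$ through its predecessors.

If $\hom(F,E)\simeq0$ on $\check Y$, then Serre duality gives $\hom(i^*E,i^*F)\simeq\hom(E,F)$. So $i^*$ turns left mutations into twists, and $U_j\cong\cO(-\chi_j)$. These objects split-generate $\Perf H_W$.

Let $\Pi_j$ be the right adjoint projection onto $\langle\cO(-\chi_j),\dots,\cO(-\chi_h)\rangle$. The same observation shows, by descending induction on $j$, that
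\[
\Tw_{U_j}\cdots\Tw_{U_h}=\Cone(i^*\Pi_ji_*\to\mathrm{id}).
\]
For $j=1$ this is $\Cone(i^*i_*\to\mathrm{id})=-\otimes\cO(-1)[2]$.
\end{proof}

Let $\cC=\Perf\bA$, and $\cC_0=\Perf\bA_0$. The morphism complexes of $\cC$ are perfect over $R$. By Nakayama's lemma an object of $\cC$ vanishes if its reduction does, and a twist is invertible if its reduction is. So \eqref{e:helix} defines objects $U_j$ and an autoequivalence $\Theta$ of $\cC$. The $U_j$ split-generate, because the $L_j$ are obtained from them by twists. Put $\cU=\bigoplus U_j$ and
\[
A=\bigoplus_{l\ge0}\Hom^0_\cC(\cU,\Theta^l\cU).
\]
The idea of forming such a ring goes back to Seidel, see \cite{Zas}.

Line bundles on $H_{W_0}$ have cohomology only in degrees $0$ and $n$. Hence $\Hom^\bullet(\cU,\Theta^l\cU)$ is free over $R$, lies in these two degrees, and commutes with base change. So $A$ is a $\mathbb T$-equivariant graded deformation of $A^0$. By Proposition \ref{p:SS}(2) and Lemma \ref{l:helix},
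\begin{equation}\label{e:base}
A_{\lambda^0}\cong A(W_a),\quad\text{where $W_a$ has an isolated singularity.}
\end{equation}

\subsection{The centre}

\begin{lem}\label{l:biv}
Suppose that $W$ has an isolated singularity, and let $B=S/W$. Then $A(W)$ has centre $B^{G^*}$, and a derivation of $A(W)$ which kills the centre is inner. Every antisymmetric biderivation of $B^{G^*}$ of degree zero vanishes.
\end{lem}

\begin{proof}
The ring $B$ is normal and Cohen--Macaulay. An element $g\ne1$ of $G^*$ fixes a subspace of $\bA^I$ of codimension at least two. If this subspace is non-zero then $W$ does not vanish on it, since otherwise it would consist of critical points of the invariant function $W$. So the fixed locus in $\Spec B$ has codimension at least two. By depth, $\HH^l(B,Bg)=0$ for $l\le1$. Now use the decomposition
\begin{equation}\label{e:sectors}
\HH^\bullet(B\rtimes G^*)=\Big(\bigoplus_{g\in G^*}\HH^\bullet(B,Bg)\Big)^{G^*}.
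\end{equation}
It gives $\HH^0=B^{G^*}$ and $\HH^1=\operatorname{Der}(B)^{G^*}$. The latter embeds in $\operatorname{Der}(B^{G^*})$. This proves the first two claims.

A biderivation of $B^{G^*}$ lifts to the locus where $G^*$ acts freely, and extends to $B$ by normality. Its components $\pi_{ij}=\{z_i,z_j\}$ form a $2$-cycle in the Koszul complex of $(\partial W/\partial z_i)_i$ on $B$. The second homology of this complex is $\operatorname{Tor}_2^S(S/(\partial W),B)=0$. So $\pi_{ij}=\sum_l\tau_{ijl}\,\partial W/\partial z_l$ with $\tau$ antisymmetric. If $\pi$ has degree zero, then $\tau_{ijl}$ has degree $1/d_i+1/d_j+1/d_l-1<0$. Hence $\pi=0$.
\end{proof}

\begin{prop}\label{p:central}
The algebra $A$ is a central deformation of $A^0$.
\end{prop}

\begin{proof}
Let $\fp\subset R$ be the kernel of specialization at $\lambda^0$, and let $k$ be its residue field. By \eqref{e:base}, the conclusions of Lemma \ref{l:biv} hold for $A_k$, since they can be checked after field extension. We show by induction on $l$ that every homogeneous $c\in Z(A_k)$ has a central lift over $R_\fp/\fp^l$.

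Choose a lift $\tilde c$ over $R_\fp/\fp^{l+1}$ which is central modulo $\fp^l$. Then $[\tilde c,-]$ induces a derivation $\partial_c:A_k\to A_k\otimes\fp^l/\fp^{l+1}$. For central $c$ and $c'$ we have $\partial_c(c')=-\partial_{c'}(c)$. This expression is therefore an antisymmetric biderivation of $Z(A_k)$ of degree zero, so it vanishes. Hence $\partial_c$ is inner, and $\tilde c$ can be corrected to a central element.

Thus in each degree the commutator matrix has the same rank over $\K$ as over $k$. The centres of $A_k$ and $A^0$ have the same Hilbert function. So the rank over $\K$ is also the rank modulo $\fm$. As $R$ is a domain, the matrix has constant rank.
\end{proof}

\subsection{Recovering the category}

Let $\check X_R=(\Xb_R,\cA_R)$ be defined by $A$. Choose $\mathbb T$-homogeneous central lifts $c_i\in A_1$ of the elements $z_i^{d_i}$. They have no common zero on the closed fibre of $\Xb_R$, hence none on $\Xb_R$.

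\begin{prop}\label{p:recon}
There is an $R$-linear quasi-equivalence $\Perf\check X_R\simeq\cC$.
\end{prop}

\begin{proof}
Work with a DG model of $\cC$. The full subcategory on the objects $\Theta^l\cU$, for $l\in\Z$, has no cohomology in negative degrees. Its truncation $\tau_{\le0}$ is therefore quasi-equivalent to the category of graded $A$-modules $A(l)$. This gives a functor from perfect complexes of graded $A$-modules to $\cC$. Modulo $\fm$ it is sheafification on $H_{W_0}$.

Consider the twists of the Koszul complex of $(c_i)$ on $A$. Their images vanish modulo $\fm$, so they vanish. By the localization theorem \cite{Nee}, the quotient by these complexes is $\Perf\check X_R$, up to summands. We obtain a functor $\Perf\check X_R\to\cC$.

On both sides the morphism complexes are perfect over $R$ and compatible with base change. The functor is fully faithful modulo $\fm$, hence fully faithful. Its image contains the $U_j$, which split-generate.
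\end{proof}

\section{Versality}\label{s:vers}

\subsection{First-order deformations}

\begin{lem}\label{l:tangent}
The first-order graded deformations of $A^0$ form a finite-dimensional space. The central ones have weights in $\Xi_0$, and those of weight $\vp$ form a space of dimension at most $m_\vp$. This space contains the non-zero class of $W_0+\varepsilon z^\vp$.
\end{lem}

\begin{proof}
The grading of $A^0$ differs from $\deg$ by an inner derivation. So we must compute the part of $\HH^2$ with $\deg=0$ in \eqref{e:sectors}, for $B=S/W_0$.

The Koszul--Tate resolution of the diagonal of a hypersurface computes $\HH^\bullet(B,Bg)$ by the complex
\[
B[\eta_i,t]_{i\in I},\qquad
d=\sum_i(1-g_i)z_i\eta_i+t\sum_iW_i\frac{\partial}{\partial\eta_i}.
\]
Here $\eta_i$ is odd, of cohomological degree $1$ and multidegree $-e_i$. The variable $t$ has cohomological degree $2$ and multidegree $-e_I$. The $W_i$ are difference derivatives of $W_0$ evaluated at $(z,gz)$. The $G^*$-invariants are the elements with multidegree in $\Mb$.

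First let $g=1$, so that $W_i=\partial W_0/\partial z_i$. The classes divisible by $t$ come from $S/(\partial W_0)$. They have basis $tz^\vp$ for $\vp\in\Xi_0$, and they are the deformations $W_0+\varepsilon z^\vp$. The remaining cocycles are bivectors with $\sum_i\pi_{ij}W_i=0$ in $B$. Restricting to $z_i=0$ shows that $z_i$ divides $\pi_{ij}$, and likewise $z_j$ does. So $\pi_{ij}=c_{ij}z_iz_j$ with $c_{ij}\in\C$. These classes have weight zero. If $c_{ij}\ne0$, then lifts of $z_i^{d_i}$ and $z_j^{d_j}$ do not commute, so the deformation is not central.

Now let $g\ne1$, and let $K$ be the set of coordinates which it moves. Then $|K|\ge2$. Filter by powers of $t$, so that the first differential is the Koszul differential of $(z_i)_{i\in K}$ on $B$. Since $W_0\in(z_i)_{i\in K}$, its cohomology is free over $\C[z_i,\eta_i,t]_{i\notin K}$ on two generators. One is $\eta^K$. The other, $\psi$, has cohomological degree $|K|-1$ and multidegree $e_I-e_K$.

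A monomial multiple of $\psi$ of cohomological degree $2$ has multidegree $m+e_I-e_{K'}$, with $m\ge0$ and $|K'|=3$. This has positive $\deg$, so it does not contribute. What remains is $z^m\eta_i\eta_j$, with $K=\{i,j\}$ and $m_i=m_j=0$. Its multidegree must be $\vp-e_I$, where $\vp\in\Xi_0$ vanishes exactly at $i$ and $j$. For a given $\vp$ there is one such monomial for each $g\in G^*_{ij}\setminus\{1\}$.

By Lemma \ref{l:div}, the total dimension in weight $\vp$ is at most $m_\vp$. The central deformations form a $\mathbb T$-invariant subspace, and we have seen that its weight-zero part vanishes.
\end{proof}

The miniversal graded deformation of $A^0$ therefore exists. It can be chosen $\mathbb T$-equivariant, and so that it induces equivariant deformations by equivariant maps \cite{Rim}. Its closed subscheme of central deformations is $V$. By Proposition \ref{p:central}, $A$ is induced by an equivariant map
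\[
\Psi:\Spec R\to V .
\]
By Proposition \ref{p:recon}, $\cC$ is the base change along $\Psi$ of $\Perf\check X_V$.

\subsection{The leading terms of the mirror map}

\begin{prop}\label{p:lead}
There is an isomorphism $\cO_V\cong\C[[b_p]]_{p\in P}$, with $b_p$ of weight $\iota(p)$, such that
\begin{equation}\label{e:lead}
\Psi^*b_p=r_p+\big(\text{terms $r^u$ with }\lambda^0(u)>\lambda^0_p\big).
\end{equation}
In particular $\Psi^*$ is injective and $J\ne0$.
\end{prop}

\begin{proof}
Choose a minimal set of homogeneous generators $b_\alpha$ of the maximal ideal of $\cO_V$. Their weights lie in $\Xi_0$, and at most $m_\vp$ of them have weight $\vp$. For these, Lemma \ref{l:cone} gives
\[
\Psi^*b_\alpha=\sum_{\iota(p)=\vp}c_{\alpha p}r_p+(\text{terms of higher $\lambda^0$-order}).
\]
We claim that the matrix $(c_{\alpha p})$ is injective.

Let $(x_p)$ lie in its kernel. By Lemma \ref{l:cone} there is a homomorphism $\gamma:R\to\C[[t]]$ which kills $r^u$ when $\lambda^\vp(u)>0$, and sends $r_p$ to $x_pt$ when $\iota(p)=\vp$. No other element of $\Xi_0$ is a non-negative multiple of $\vp$ in $M$. So $\gamma$ kills every $\Psi^*b_\alpha$. Hence $\gamma^*\cC$ is a trivial deformation, and its Hochschild cohomology $\HH^\bullet(\cC_0)[[t]]$ has no $t$-torsion.

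The cocycle $\gamma(\vartheta_p\mu^*)$ is $t$ times a cocycle whose reduction represents $x_py_p$. By \eqref{e:nil} and the absence of torsion, the class of the latter cocycle is nilpotent. So $x_py_p$ is nilpotent, and Proposition \ref{p:SS}(3) forces $x_p=0$. This proves the claim.

It follows that there are exactly $m_\vp$ generators of weight $\vp$, and a linear change of them gives \eqref{e:lead}. The composite $\C[[b_p]]\to\cO_V\to R$ preserves the terms of lowest $\lambda^0$-order, so it is injective. Hence $\cO_V=\C[[b_p]]$. The lowest term of $J$ is $\prod r_p$.
\end{proof}

From now on we regard $\cO_V$ as a subring of $R$.

\subsection{A criterion for smoothness}

The closed fibre of $\Xb_V$ is the toric boundary of a Gorenstein toric Fano variety. It is reduced and Gorenstein, with trivial dualizing sheaf. Its structure sheaf has cohomology $\C$ in degrees $0$ and $n$, and zero otherwise. On this fibre $\cA$ is maximal Cohen--Macaulay, and its dual $\omega_\cA$ is locally projective over $\cA$. By flatness and properness these properties hold on all fibres, and the relative dualizing sheaf has a generator $\Omega$.

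Let $\epsilon\in A_0$ be the idempotent of $U_1$. Then $\epsilon\cA\epsilon=\cO_{\Xb}$, because this holds on the closed fibre.

\begin{prop}\label{p:smooth}
Let $x:R\to k$ be a homomorphism to a field, with $x(J)\ne0$. Then $\Perf\check X_x$ is homologically smooth and equals $D^bCoh(\check X_x)$. The variety $\Xb_x$ is normal with rational singularities, and $\cA_x$ is generically a matrix algebra.
\end{prop}

\begin{proof}
We use Koszul objects, as in \cite{BIK}. Identify bimodules over $\Perf\check X_V$ with complexes of $\cA\boxtimes\cA^{op}$-modules on $\Xb_V\times_V\Xb_V$, and let $\Delta$ be the diagonal. For $i\in I$, let $b_i$ be the unique coordinate of weight $d_ie_i$. Put
\[
\xi_i=\KS(\partial/\partial b_i):\Delta\to\Delta[2],\qquad
\mathcal K=\Cone(\xi_1)\otimes_\cA\cdots\otimes_\cA\Cone(\xi_{n+2}).
\]

We claim that $\mathcal K$ is perfect. It is bounded and coherent, so this can be checked at the closed points of its support, after derived restriction to the closed fibre. Every such point lies in a chart $z_i\ne0$. Moreover $\mathcal K$ is a finite extension of shifts of $\Cone(\xi_i)$. So it suffices to treat $\Cone(\xi_i)$ in that chart.

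By Lemma \ref{l:tangent}, on the closed fibre $\xi_i$ is a non-zero multiple of the Kodaira--Spencer class of the pencil $W_0+tz_i^{d_i}$. Let $\cA'$ be the sheaf of algebras of the total space of this pencil. The cone of the Kodaira--Spencer class is a shift of $\cA\otimes^L_{\cA'}\cA$, which is the restriction of the diagonal of $\cA'$. Where $z_i\ne0$, the total space is an open substack of the smooth stack $\check Y$. So its diagonal is perfect, which proves the claim.

The chain rule gives $\KS(\vartheta_p)=\sum_{p'}\vartheta_p(b_{p'})\KS(\partial/\partial b_{p'})$. Since $x(J)\ne0$, each $\xi_i$ is a linear combination of the $\KS(\vartheta_p)$ at $x$. So it is nilpotent there, by \eqref{e:nil}. If $\xi_i^l=0$, then $\Delta_x$ is a summand of $\Cone(\xi_i^l)$ up to shift, and so it is split-generated by $\Cone(\xi_i)$. Applying this to each $i$ in turn, we see that $\mathcal K_x$ split-generates $\Delta_x$. Hence $\Delta_x$ is perfect.

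In particular $\cA_x$ has finite global dimension locally. Since it is maximal Cohen--Macaulay with projective dual, it is homologically homogeneous. Such a ring is a product of prime rings, and its centre is normal with rational singularities \cite{BH,SV}. As $\Xb_x$ is connected and $\epsilon\cA_x\epsilon=\cO$, the generic stalk is a matrix algebra.
\end{proof}

\section{The mirror map is \'etale}\label{s:etale}

\subsection{Comparison of connections}

By Propositions \ref{p:lead} and \ref{p:smooth}, $\cC_\K$ is smooth. So Theorem \ref{t:found}(4) applies to it.

Choose a finitely generated subring $\cO_Q\subset\cO_V$, and put $Q=\Spec\cO_Q$. We take it large enough that $\Xb_V$, $\cA_V$ and $\Omega$ descend to $Q$. We also arrange that $\Xb_Q\to Q$ is flat and projective, with connected reduced Gorenstein fibres, and that $\Omega$ generates its dualizing sheaf.

Let $f:X'\to\Xb_{\C(Q)}$ be a resolution of the generic fibre. The singularities are rational, so $\Omega$ spans $H^0(X',\Omega^n)$. Let $\bL\subset H^n_{dR}(X')$ be the smallest subspace which contains $\Omega$ and is stable under the Gauss--Manin connection.

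For a smooth projective variety, periodic cyclic homology is identified with de Rham cohomology, compatibly with the connections, Hodge filtrations and pairings. This is \cite[Conjecture 1.14]{GPS}, proved by Tu (see \cite[\S1.5]{GS}).

\begin{lem}\label{l:compare}
There is an injective horizontal map $\bL\otimes_{\C(Q)}\K\to\bH$ which sends $\Omega$ to $c\cdot1$, with $c\in R^\times$.
\end{lem}

\begin{proof}
Work over $\C(Q)$, and let $\mathcal D=\Perf\check X_{\C(Q)}$. This category is smooth and proper. The coherent sheaf $f^*(\cA\epsilon)$ defines a functor $\Phi:\mathcal D\to D^bCoh(X')$, with a right adjoint $\Phi^!$. Both are linear over $\Perf\Xb$. They are inverse to each other over the generic point of $\Xb$, and $\Phi(\epsilon\cA)=\cO_{X'}$.

Let $\alpha\in H^n(\cO_{\Xb})=H^n(\cO_{X'})$ be Serre dual to $\Omega$. For an object $F$ of either category, let $[\alpha_F]\in\HH_n$ be the class of $\alpha\cdot\mathrm{id}_F$. It is additive in $F$. It vanishes when $F$ has support of dimension less than $n$, because $\alpha$ restricts to zero on any subscheme of that dimension. Therefore
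\[
\Phi_*[\alpha_{\epsilon\cA}]=[\alpha_\cO],\qquad
\Phi^!_*[\alpha_\cO]=[\alpha_{\epsilon\cA}].
\]

Over $R$, the class $\alpha$ generates $\Hom^n(U_1,U_1)$. So $\int_X\OC[\alpha_{\epsilon\cA}]$ is a unit of $R$, by Theorem \ref{t:found}(2). Let $\Omega'$ be the element of the line $\HH_{-n}(\mathcal D)$ whose Mukai pairing with $[\alpha_{\epsilon\cA}]$ is $1$. Then $\OC(\Omega')\in R^\times\cdot1$.

The maps $\Phi_*$ and $\Phi^!_*$ are adjoint for the Mukai pairings \cite{CW}. Hence $\Phi_*\Omega'=\pm\Omega$ and $\Phi^!_*\Omega=\pm\Omega'$. On periodic cyclic homology both maps are horizontal and preserve the Hodge filtration, whose smallest step is $\HH_{-n}$. So $\Phi_*\Phi^!_*$ acts by a sign on $\Omega$, and hence on $\bL$. The required map is induced by $\Phi^!_*$.
\end{proof}

\subsection{No divisor is contracted}

Let $Z\subset\Spec R$ be a prime divisor on which no monomial vanishes identically, and let $\pi$ be a uniformizer of its local ring $R_Z$. An ideal of $R$ preserved by all $\vartheta_p$ is generated by monomials. So some $\vartheta_p\pi$ is a unit of $R_Z$.

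The next proposition says that $\Psi|_Z$ is generically an immersion. The proof uses the $L^2$ norm of $\Omega$, as in the study of Weil--Petersson distance in \cite{Wan}.

\begin{prop}\label{p:imm}
Let $v=\sum v_p\vartheta_p$ with $v_p\in R_Z$. If $\pi$ divides $v(\pi)$ and every $v(b_p)$, then it divides every $v_p$.
\end{prop}

\begin{proof}
\emph{Step 1: a plurisubharmonic function.} Over a smooth dense open subset $Q^\circ\subset Q$, the variety $X'$ spreads out to a smooth projective family. By Deligne's semisimplicity theorem \cite{Del}, its $H^n$ is a sum of irreducible complex variations of Hodge structure tensored with constant Hodge structures. The line bundle $F^n=\langle\Omega\rangle$ lies in one irreducible subvariation. So $\bL$ is this subvariation.

Choose a projective, generically finite surjection $\rho:Q'\to Q$ with $Q'$ smooth. We arrange that the complement of $\rho^{-1}(Q^\circ)$ is a simple normal crossings divisor $\bigcup E_i$, with unipotent local monodromies $\exp N_i$. Let $\overline\bL$ be the canonical extension of $\bL$ to $Q'$. The line $F^n$ extends to a subbundle of it \cite{Sch}.

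For $s\in Q(\C)$, let $\|\Omega\|^2(s)\in(0,\infty]$ be the integral of $|\Omega|^2$ over the smooth locus of $\Xb_s$. By Fatou's lemma this function is lower semicontinuous, so it is locally bounded away from zero. Put $\varphi=-\log\|\Omega\|^2\circ\rho$ on $\rho^{-1}(Q^\circ)$. Griffiths' curvature formula reads
\begin{equation}\label{e:curv}
\partial\bar\partial\varphi(w,\bar w)=\|\nabla_w\Omega\bmod F^n\|^2/\|\Omega\|^2 .
\end{equation}
So $\varphi$ is plurisubharmonic. It is bounded above near every point of $Q'$, so it extends to a plurisubharmonic function on $Q'$. By the maximum principle, the extension is constant on each connected component of each fibre of $\rho$.

\emph{Step 2: the variation extends at the centre of $Z$.} Let $\K'$ be a finite extension of $\K$ containing $\C(Q')$. Let $\cO'\subset\K'$ be a discrete valuation ring dominating $R_Z$, with uniformizer $\pi'$, residue field $k'$ and ramification index $\nu$. As $\rho$ is proper, we get a map $\Spec\cO'\to Q'$. Let $\zeta$ be the image of the closed point, and let $C$ be its closure.

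There are two $\cO'$-lattices in $\bL\otimes\K'$. The first is the pullback of $\overline\bL$. Its connection is logarithmic, with nilpotent residue proportional to $\sum a_iN_i$. Here the sum is over the $E_i$ containing $\zeta$, and all $a_i>0$. The second is the intersection with $H^{ev}(X;\C)\otimes\cO'$, taken via Lemma \ref{l:compare}. Its connection is regular.

For suitable $p$, the derivation $(\pi')^{\nu-1}\vartheta_p$ preserves $\cO'$ and takes $\pi'$ to a unit. With respect to such a derivation, a logarithmic lattice with nilpotent residue is unique. So the two lattices agree, and $\sum a_iN_i=0$ on $\bL$.

By Cattani--Kaplan \cite{CK}, applied to the sum of $\bL$ and its complex conjugate, all positive combinations of these $N_i$ have the same weight filtration. Hence they all vanish, and so does each $N_i$. Thus $\overline\bL$ is a polarized variation of Hodge structure near a general point of $C$.

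The norm of $\Omega$ is bounded below there, so this rational section of $F^n$ has no divisor of zeros through $\zeta$. Thus $\Omega=\Omega_1/u$, with $\Omega_1$ a local generator of $F^n$ and $u\in\cO_{Q',\zeta}$. By Lemma \ref{l:compare}, $\Omega=c\cdot1$ is primitive in the lattice. So $u$ is a unit. Therefore $\varphi$ is smooth, and \eqref{e:curv} holds, near a general point of $C$.

\emph{Step 3: the class $\sum v_pD_p$ vanishes on $Z$.} Since $\varphi$ is locally constant on the fibres of $\rho|_C$, equation \eqref{e:curv} gives $\nabla_w\Omega\in F^n$ at $\zeta$, for every derivation $w$ of $\C(C)$ over $\C(\rho(C))$.

The derivation $v$ preserves $\pi R_Z$. Hence it preserves $\cO'$ and $\pi'\cO'$, and induces a derivation of $k'$. By the chain rule, this derivation kills the image of $\cO_V$, and so it kills $\C(\rho(C))$. It follows that $\nabla_v\Omega$ is a multiple of $\Omega$ in $H^{ev}(X;k')$. But
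\[
\nabla_v(c\cdot1)=v(c)\cdot1-c\sum v_pD_p .
\]
So $\sum v_pD_p=0$ in $H^2(X;k')$.

\emph{Step 4: the torus directions.} By Lemma \ref{l:div}, there is $m\in\Hom(M,k')$ with $v_p=m(\iota(p))$ in $k'$. Then $m(\iota(p))\,b_p=v(b_p)=0$ in $k'$. Suppose that $m\ne0$. The weights of the $b_p$ which do not vanish on $Z$ then lie in a hyperplane. So some $\Gm\subset\mathbb T$ fixes $\Psi(Z)$ pointwise.

This subgroup acts on $\Xb_{k'}$. The action is non-trivial, because the sections $c_i$ of $\cO(1)$ do not all have the same $\Gm$-weight. By spreading out, $\Xb_s$ has a non-trivial $\C^*$-action for general $s\in\rho(C)$. The form $\Omega$ is an eigenvector for this action. On an invariant open subset of the form $\C^*\times U$ it is therefore $t^j\,dt/t\wedge\Omega_U$, and so $\|\Omega\|^2(s)=\infty$. On the other hand, Step 2 and lower semicontinuity give $\|\Omega\|^2(s)<\infty$. Hence $m=0$.
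\end{proof}

\subsection{There is no ramification}

\begin{proof}[Proof of Theorem \ref{t:D}]
Suppose that the theorem fails. Then $J$ vanishes on a prime divisor $Z$ as above, to some order $\nu-1\ge1$.

\emph{Step 1: a deck transformation.} By Proposition \ref{p:imm}, $d\pi$ and all but one of the $db_p$ are linearly independent at the generic point of $Z$, as covectors on the span of the $\vartheta_p$. Choose a one-dimensional prime of $R$ lying on $Z$ at which this remains true, and at which the monomials and $J/\pi^{\nu-1}$ are units. Its normalization is a local homomorphism $x:R\to\C[[T]]$.

Write $\kappa(u)=\operatorname{val}x(r^u)$. This linear function is positive on $NE\setminus0$. So $\kappa$ lies in the interior of $\Nef$, and its class in $H^2(X)$ is \emph{ample}.

Let $k=\C((T))$, and define
\[
R\to k[[t_p]]_{p\in P},\qquad r^u\mapsto x(r^u)\,e^{\langle u,t\rangle}.
\]
This homomorphism takes $\vartheta_p$ to $\partial/\partial t_p$. Its kernel is preserved by the $\vartheta_p$ and contains no monomial, so it is injective. Let $\mathbb F$ be the fraction field of $k[[t]]$.

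Take $w_1=\pi$ and the chosen functions $b_p-x(b_p)$ as coordinates $w_1,w_2,\dots$ on $k[[t]]$. The $w_1$-derivative of the remaining $b_p$ is $w_1^{\nu-1}$ times a unit. After multiplying $w_1$ by a unit, that $b_p$ is a constant multiple of $w_1^\nu$ plus a function of $w_2,w_3,\dots$. Let $s$ be the automorphism of $k[[t]]$ over $k$ which multiplies $w_1$ by a primitive $\nu$th root of unity and fixes the other $w_j$. It fixes every $b_p$, and hence all of $\cO_V$ by Taylor expansion.

Write $r_p=\gamma_pT^{\kappa_p}e^{\ell_p}$, with $\gamma_p\in\C^*$ and $\ell_p-t_p\in T\C[[T]]$. Let $\delta$ be the derivation of $k[[t]]$ which extends $T\partial/\partial T$ and satisfies $\delta\ell_p=-\kappa_p$. It kills $R$. The $k$-linear derivation $s\delta s^{-1}-\delta$ kills all the $b_p$, so it vanishes because $J\ne0$. Thus $s$ commutes with $\delta$.

\emph{Step 2: $s$ acts linearly on $H^2(X)$.} This is a version of the characterization of flat coordinates by monodromy (compare \cite[\S2]{GPS}).

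The category $\cC_\K$ is defined over the fraction field of $\cO_V$. The same is therefore true of $\bH$, its connection, and the line $\K\cdot1$. So $s$ and $\delta$ act on $\bH\otimes\mathbb F$, and they commute. The action of $s$ preserves the line $\mathbb F\cdot1$ and the space of sections which are flat in the $t$-directions. The action of $\delta$ kills $H^{ev}(X;\C)\otimes R$.

Put $\ell=\sum\ell_pD_p$. The flat sections of the quantum connection are
\[
\sigma(\alpha)=\mathsf L\,(e^{\ell}\cup\alpha),\qquad\alpha\in H^{ev}(X;k).
\]
Here $\mathsf L\in\operatorname{End}(H^{ev}(X;\C))\otimes R$ is the usual fundamental solution. Since $D_p\star1=D_p$, the image of $\mathsf L-\mathrm{id}$ lies in $H^{\ge4}$. We have $\delta\sigma(\alpha)=\sigma(T\partial_T\alpha-\kappa\cup\alpha)$. So the flat sections killed by a power of $\delta$ are exactly those with $\alpha\in H^{ev}(X;\C)$.

Hence $s$ induces an automorphism of $H^{ev}(X;\C)$ which commutes with $\kappa\cup$. By the hard Lefschetz theorem, the weight filtration of $\kappa\cup$ is the filtration by the $H^{\ge2j}$. So $s$ preserves this filtration. Let $g_j$ be the induced automorphism of $H^{2j}$. The scalars $g_0$ and $g_n$ agree, because $\kappa^n\ne0$. Therefore $g=g_0g_1^{-1}\in GL(H^2(X;\C))$ satisfies
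\begin{equation}\label{e:vol}
\int_Xg(\alpha)\,\kappa^{n-1}=\int_X\alpha\,\kappa^{n-1}\qquad\text{for all }\alpha\in H^2(X;\C).
\end{equation}

In the flat frame, the section $1$ has coordinates $1-\ell$ modulo $H^{\ge4}$. Since $s$ preserves the line it spans, $s(\ell)-g(\ell)$ is constant. As $s$ fixes $k$ and the origin $t=0$, we conclude that
\begin{equation}\label{e:lin}
s\langle u,t\rangle=\langle g^\vee u,t\rangle\qquad\text{for all }u\in H_2,
\end{equation}
where $g^\vee$ is the transpose of $g$.

\emph{Step 3: $g$ is the identity.} Let $\beta\in H_2\cap\Z^P_{\ge0}$. The monomial $b^\beta$ has weight zero, so $b^\beta=\sum_{u\in H_2}c_ur^u$ in $R$. It is fixed by $s$, so \eqref{e:lin} gives
\[
\sum_uc_u\,x(r^u)\,e^{\langle u,t\rangle}=\sum_uc_u\,x(r^u)\,e^{\langle g^\vee u,t\rangle}.
\]
Modulo any power of $T$ these sums are finite, and distinct exponentials are linearly independent. So $g^\vee$ preserves the set $\{u:c_u\ne0\}$. By \eqref{e:lead}, $\beta$ is the unique element of this set on which $\lambda^0$ is smallest. Hence $g^\vee\beta\in H_2$, and
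\begin{equation}\label{e:pos}
\lambda^0(g^\vee\beta)\ge\lambda^0(\beta),\quad\text{with equality only if }g^\vee\beta=\beta.
\end{equation}

The $\iota(p)$ satisfy a linear relation with all coefficients positive, so such $\beta$ span $H_2\otimes\Q$. In particular $g$ is rational. By \eqref{e:pos}, the class $g\lambda^0-\lambda^0$ is non-negative on $(H_2\otimes\R)\cap\R^P_{\ge0}$. By Farkas' lemma it is the class of an effective $\R$-divisor $E$ supported on $D$. Equation \eqref{e:vol} gives $E\cdot\kappa^{n-1}=0$. Since $\kappa$ is ample, $E=0$. So equality always holds in \eqref{e:pos}, and $g=\mathrm{id}$.

\emph{Step 4: conclusion.} The tangent vector $\partial/\partial w_1$ at the origin is an eigenvector of $s$ with non-trivial eigenvalue. By \eqref{e:lin} and Step 3, it kills $\langle u,t\rangle$ for all $u\in H_2$. So it is tangent to the $\mathbb T$-orbit. But $J$ is homogeneous, so the $\mathbb T$-orbits are tangent to $Z=\{w_1=0\}$. This is a contradiction.
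\end{proof}

\subsection{Split-generation}

\begin{proof}[Proof of Theorem \ref{t:A}]
The description of $\cO_V$ is Proposition \ref{p:lead}. Let $b_p(\lambda)$ be the image of $b_p\in\fm$ under $r^u\mapsto q^{\lambda(u)}$, and write $b=b(\lambda)$. No monomial vanishes at this point, so $J$ does not vanish there, by Theorem \ref{t:D}. By Propositions \ref{p:recon} and \ref{p:smooth}, the category $\Perf\bA_\lambda\simeq D^bCoh(\check X_b)$ is smooth. By Theorem \ref{t:found}(3), it is all of $D^\pi\fuk(X,\omega_\lambda)$.

The statement about valuations follows from \eqref{e:lead}, since $\lambda^0$ is interior to $\Nef$. The properties of $\Xb_b$ were established in and before Proposition \ref{p:smooth}.

We also know that $\cA_b$ is homologically homogeneous. To see that it is a noncommutative crepant resolution, it remains to show that $\cA_b=\mathcal End(\cA_b\epsilon)$. Both sheaves are reflexive, so we may check this at a point of codimension one. There $\cA_b$ is a hereditary order in a matrix algebra over a discrete valuation ring. Let $\mathfrak r$ be its radical, and let $l$ be such that the uniformizer generates $\mathfrak r^l$. The dual bimodule of the order is then $\mathfrak r^{1-l}$. The Calabi--Yau structure gives a bimodule isomorphism $\omega_{\cA_b}\cong\cA_b$, so $l$ divides $1-l$. Thus $l=1$ and the order is maximal, as required.
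\end{proof}

\begin{proof}[Proof of Corollary \ref{t:B}]
The sheaf $\cA_b\epsilon$ is a direct sum of $h$ reflexive sheaves of rank one. Fix a generic stability parameter, and form the moduli scheme of stable $\cA_b$-modules of dimension vector $(1,\dots,1)$, as in \cite[\S6.2]{VdB}. It is projective over $\Xb_b$ and carries a universal module.

Van den Bergh proves that, for a noncommutative crepant resolution of an affine Gorenstein threefold, the main component of this scheme is a crepant resolution and the universal module induces a derived equivalence \cite[Theorem 6.3.1]{VdB}. Both conclusions are local over $\Xb_b$, so they hold globally.
\end{proof}

\begin{proof}[Proof of Corollary \ref{t:C}]
The rank of $\KS:\operatorname{Der}_\C(\Lambda)\to\HH^2$ is a Morita invariant. Every additive map $\phi:\R\to\Q$ defines a derivation $q^x\mapsto\phi(x)q^x$ of $\Lambda$, which restricts to $\sum\phi(\lambda_p)\vartheta_p$ on $R$. By the hypothesis on $\lambda$, each $\vartheta_p$ arises in this way. By Theorem \ref{t:found}(1) and (3), the rank for the Fukaya category is therefore $\dim H^2(X)=|P|-n-1$.

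Suppose that this category is $D^bCoh(H_{W_a})$. It is proper, so $H_{W_a}$ is smooth. Also $\HH^1=H^1(X;\Lambda)=0$, so $H_{W_a}$ has no non-zero vector fields. Hence the $\mathbb T$-orbit of $a$ has dimension $n+1$. The class $\KS(v)$ depends linearly on $(v(a_\vp))_\vp\in\Lambda^{\Xi_0}$, and it vanishes when this vector is tangent to the orbit. So the rank is at most $|\Xi_0|-n-1$. This contradicts $|P|>|\Xi_0|$.
\end{proof}

\end{document}
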